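\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\HO}{\mathrm{H}}
\newcommand{\BPS}{\mathcal{BPS}}
\newcommand{\IC}{\mathcal{IC}}
\newcommand{\cms}{/\!\!/}
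\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}

\title{Threshold bound states and BPS cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we count the square-integrable ground states of gauged quantum mechanics with four supercharges at zero Fayet--Iliopoulos parameter. The gauge group is any compact connected Lie group, the matter is any orthogonal representation, and the superpotential is any invariant polynomial which confines the matter fields. The Coulomb branch is not lifted, so the states to be counted are bound states at threshold. We prove that they have spin zero and that their number is the dimension of the BPS cohomology of the quotient stack with potential. The main step is a vanishing theorem for critical orbits with infinite stabilizer, which combines a mass deformation with the Harish-Chandra homomorphism. For symmetric quivers with confining potential, this identifies Donaldson--Thomas invariants with numbers of normalizable wave functions. As an application, two branes on Laufer's flopping curve form exactly one bound state.
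\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the relation between two spaces attached to a representation $V$ of a compact Lie group $K$ and an invariant polynomial $W$ on $V$. Both are called spaces of BPS states. The first is the $L^2$-kernel of a Schr\"odinger operator, the Hamiltonian of four-dimensional $\mathcal N=1$ gauge theory reduced to one dimension. For quivers, this is Denef's model for bound states of D-branes \cite{Denef}. The second is the BPS cohomology of the stack $V/G$ with potential $W$, where $G$ is the complexification of $K$.

BPS cohomology comes from the integrality conjecture of Kontsevich and Soibelman \cite{KS}. For quivers, it was identified with the vanishing cycle cohomology of the intersection complex of $V\cms G$ by Meinhardt--Reineke and Davison--Meinhardt \cite{MR,DM}. It has since been defined for general reductive groups \cite{Hennecart,BDIKP}; see \cite{Davison} for a survey. Physicists expect the resulting integers to count normalizable ground states; see for example \cite{DenefMoore,LeeYi}.

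When the Fayet--Iliopoulos parameter vanishes, this expectation meets an analytic obstacle. The Hamiltonian involves three $\Lie K$-valued coordinates besides the matter fields, and its potential vanishes on unbounded families of commuting triples. These families form the Coulomb branch. One cannot expect a spectral gap, and the index computed by localization \cite{HKY} need not count ground states \cite{LeeYi}. The same difficulty is well known for D0-branes \cite{Yi,SS}.

In this paper, we prove that the two spaces have the same dimension when $V$ is orthogonal and $W$ confines the matter fields. Symmetric quivers, and adjoint matter for any gauge group, give orthogonal representations.

We briefly describe the argument. Ground states decay in the matter directions (\S\ref{sec:decay}). This lets us decompose the space of ground states over the critical points of $W$ in $V\cms G$ (\S\ref{sec:local}), and show that its dimension is insensitive to lower order terms (\S\ref{sec:deformation}). We are then reduced to nondegenerate critical orbits. A mass deformation shows that certain operators of nonzero spin kill the cohomology classes of ground states (\S\ref{sec:mass}). At an orbit with infinite stabilizer, these operators generate the unit ideal, so the orbit carries no ground state. An orbit with finite stabilizer carries exactly one (\S\ref{sec:nondegenerate}). The BPS sheaf satisfies the same two statements (\S\ref{sec:bps}). Appendix~\ref{app:algebra} verifies the supersymmetry algebra, and Appendix~\ref{app:examples} contains examples.

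\providecommand{\Lie}{\operatorname{Lie}}

\subsection{Main results}

Let $K$ be a compact connected Lie group and $V\neq0$ a unitary representation of $K$. Throughout, $V$ is \emph{orthogonal}: it has a nondegenerate invariant symmetric bilinear form. We let $\pi\colon V\to Y\coloneqq V\cms G$ be the quotient map, $\mu$ the real moment map with $\mu(0)=0$, and $W\in\C[Y]$.

\begin{definition}\label{def:confining}
We say that $W$ is \emph{confining} if
\[
 \frac{|dW(\phi)|^2}{1+|\partial^2W(\phi)|}\longrightarrow\infty\qquad\text{as $\phi\to\infty$ in the set $\{|\mu(\phi)|\leq|\phi|\}$.}
\]
We say that $W$ is \emph{strongly confining} if it has degree $k\geq3$ and all critical points of its leading form lie in the nullcone $\pi^{-1}(\pi(0))$.
\end{definition}

Strongly confining potentials are confining, because $\mu^{-1}(0)$ meets the nullcone only at $0$. A generic invariant polynomial of sufficiently divisible degree is strongly confining (Lemma~\ref{lem:generic}).

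We let $Y_W\subset Y$ be the image of the critical locus of $W$. By the Kempf--Ness theorem, it is also the image of the critical points lying in $\mu^{-1}(0)$. If $W$ is confining, $Y_W$ is therefore a compact affine variety, hence a finite set.

\subsubsection{Ground states and BPS cohomology}
We denote by $\CH_W$ the space of gauge invariant $L^2$ ground states (\S\ref{sec:qm}). The rotation group $\mathrm{SU}(2)$ acts on it. A point of $V$ is \emph{stable} if its orbit is closed and its stabilizer is finite. The BPS sheaf is
\[
 \BPS_W\coloneqq\bigoplus_{a\in\C}\varphi^p_{W-a}\IC(Y)
\]
if $V$ has a stable point, and it is zero otherwise.

\begin{theorem}[= Theorem~\ref{thm:main}]\label{thm:intro}
Let $W$ be confining. Then $\mathrm{SU}(2)$ acts trivially on $\CH_W$ and
\[
 \dim\CH_W=\dim\HO^*(Y,\BPS_W).
\]
More precisely, there is a canonical decomposition $\CH_W=\bigoplus_{y\in Y_W}\CH_{W,y}$, and $\CH_{W,y}$ has the dimension of the stalk of $\BPS_W$ at $y$.
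\end{theorem}

A point $y\in Y_W$ is \emph{nondegenerate} if, at a point $v$ of the closed orbit over $y$, the kernel of the Hessian of $W$ is the tangent space $\g v$ to the orbit.

\begin{corollary}\label{cor:morse}
If $W$ is confining and all points of $Y_W$ are nondegenerate, then $\dim\CH_W$ is the number of stable critical orbits of $W$.
\end{corollary}

\subsubsection{Quivers with potential}
For a symmetric quiver with dimension vector $\mathbf d$, we take $K=\prod_i\mathrm U(d_i)/\mathrm U(1)$, which removes the centre of mass. Then $\BPS_W$ is the BPS sheaf of \cite{DM}, summed over all critical values.

\begin{corollary}
For a symmetric quiver with a potential that is confining in dimension $\mathbf d$, the number of normalizable bound states of charge $\mathbf d$ is the absolute value of the numerical BPS invariant of $\mathbf d$.
\end{corollary}

\begin{corollary}[Appendix~\ref{app:examples}]\label{cor:examples}
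\begin{enumerate}
\item The $\mathrm{PU}(n)$ model with two $n\times n$ matrices and Laufer's potential $\tr(A^2B-B^4/4)$ has five ground states for $n=1$, one for $n=2$, and none for $n\geq3$.
\item The tripled ADE quiver with a generic cubic potential of Cachazo--Katz--Vafa type has two ground states if $\mathbf d$ is a positive root, and none otherwise.
\end{enumerate}
\end{corollary}

\subsection{Connection to other works}
For $K$ trivial, Theorem~\ref{thm:intro} is the count of vacua of Wess--Zumino quantum mechanics by the Milnor number \cite{KL}. For gauge theories, Porrati--Rozenberg \cite{PR} and Kac--Smilga \cite{KacSmilga} proposed to count threshold states by deforming the superpotential and keeping the vacua with finite stabilizer. Corollary~\ref{cor:morse} and Lemma~\ref{lem:conservation} prove this rule for confining potentials. We do not know an earlier rigorous count for this class of models. We do not treat nonzero Fayet--Iliopoulos parameters, non-orthogonal matter, or flat directions in the matter fields. The last restriction excludes the model with sixteen supercharges.

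Several of our tools have precedents. The deformation in \S\ref{sec:qm} is the $\mathfrak{su}(2|1)$ mass deformation of \cite{Smilga,ADD}, an analogue of that of \cite{BMN}. Rotational invariance of ground states was proved for D0-branes in \cite{SSinv,HH}; see also \cite{Hitchin}. Changing a superpotential by conjugation is due to Witten \cite{Witten}. Detecting harmonic states by pairing compactly supported ones is the argument of Segal and Selby \cite{SegalSelby}. On the algebraic side, we use the decomposition theorem for $V/G\to Y$ of Hennecart and Kinjo \cite{Hennecart,Kinjo}, and the theorem of Levasseur and Stafford on the Harish-Chandra homomorphism \cite{LS1,LS2}.

\subsection{Notations and conventions}
\begin{itemize}
\item We fix an invariant bilinear form on $\g=\kk\otimes\C$ which is positive definite on $i\kk$, an orthonormal basis $(e_a)$ of $i\kk$, and unitary coordinates $(\phi^i)$ on $V$. The form encodes the gauge couplings.
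\item For $\sigma=\sum\sigma^ae_a\in\g$, we put $\sigma^*=\sum\bar\sigma^ae_a$ and $\nu=[\sigma,\sigma^*]$. We put $\mu_a(\phi)=\phi^*e_a\phi$. A dot denotes summation over $a$ or $i$.
\item Since $G$ is connected and $V$ is orthogonal, $\det V$ is the trivial character.
\item We write $\{\,,\}$ for anticommutators, $\|\cdot\|$ for the $L^2$ norm, and $C,\varepsilon$ for positive constants.
\end{itemize}

\section{Gauged quantum mechanics}\label{sec:qm}

\subsection{The supercharges}
The configuration space is $i\kk\times\g\times V$, with coordinates $(x,\sigma,\phi)$. We put $r^2=|x|^2+|\sigma|^2$. The fermionic Fock space is the exterior algebra on orthonormal generators $\lambda^a_\alpha$ and $\psi^i_\alpha$ ($\alpha=1,2$), which transform under $K$ like $x^a$ and $\bar\phi^i$. We use the same letters for the multiplication operators. A \emph{state} is a $K$-equivariant function or distribution on the configuration space with values in the Fock space.

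Let $c=x\cdot\nu$. The supercharges are
\begin{align*}
 Q_1&=e^{-c}\bigl(\lambda_1\cdot(\partial_x+\mu)+2\lambda_2\cdot\partial_{\bar\sigma}+2\psi_1\cdot(\partial_{\bar\phi}+x\phi)+2\psi_2\cdot\sigma\phi+\psi_2^*\cdot\partial W\bigr)e^{c},\\
 Q_2&=e^{-c}\bigl(2\lambda_1\cdot\partial_{\sigma}+\lambda_2\cdot(-\partial_x+\mu)+2\psi_1\cdot\sigma^*\phi+2\psi_2\cdot(\partial_{\bar\phi}-x\phi)-\psi_1^*\cdot\partial W\bigr)e^{c}.
\end{align*}
The group $\mathrm{SU}(2)$ rotates $(\operatorname{Re}\sigma,\operatorname{Im}\sigma,x)$ and acts on the index $\alpha$. Its generators are $E$, $E^*$ and $J=\frac12[E,E^*]$, where
\[
 E=\sigma\cdot\partial_x-2x\cdot\partial_{\bar\sigma}-\lambda_1\cdot\lambda_2^*-\psi_1\cdot\psi_2^*,\qquad
 J=\sigma\cdot\partial_\sigma-\bar\sigma\cdot\partial_{\bar\sigma}+\tfrac12(n_1-n_2)
\]
and $n_\alpha$ counts the fermions with index $\alpha$. We call the eigenvalue of $J$ the \emph{spin}. The supercharges form a doublet: $Q_1$ has spin $\frac12$, $[E,Q_1]=0$ and $[E^*,Q_1]=-Q_2$.

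With $h=x\cdot(\mu+\nu)$, we have
\begin{equation}\label{eq:dolbeault}
 Q_1=e^{-h}(\bar d+\delta)e^{h},\qquad
 \bar d=\lambda_1\cdot\partial_x+2\lambda_2\cdot\partial_{\bar\sigma}+2\psi_1\cdot\partial_{\bar\phi},\qquad
 \delta=2\psi_2\cdot\sigma\phi+\psi_2^*\cdot\partial W .
\end{equation}
We identify the Fock space of the $\psi_2^i$ with $\Lambda V^*$, so that $\delta=2\iota_{\sigma\phi}+dW\wedge$. Invariance of $W$ gives $\delta^2=0$, and hence $Q_1^2=0$. A state is \emph{closed} if it is killed by $Q_1$, and \emph{coclosed} if it is killed by $Q_1^*$.

\subsection{The mass deformation}
For $m\geq0$, we put
\[
 \rho=2r^2-|\phi|^2,\qquad Q_{\alpha,m}=e^{-m\rho}Q_\alpha e^{m\rho},\qquad \Delta_{\alpha,m}=\{Q_{\alpha,m},Q_{\alpha,m}^*\}.
\]
We note that $\rho$ is indefinite. The following is verified in Appendix~\ref{app:algebra}.

\begin{proposition}\label{prop:algebra}
On states, $\{Q_{\alpha,m},Q_{\beta,m}\}=0$, $\{Q_{1,m},Q_{2,m}^*\}=8mE$, and
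\begin{equation}\label{eq:gap}
 \Delta_{1,m}=\Delta_{2,m}-16mJ .
\end{equation}
\end{proposition}

The Hamiltonian is $\mathsf H\coloneqq\Delta_{1,0}=\Delta_{2,0}$. It is a Schr\"odinger operator with polynomial coefficients. We define $\CH_W$ as the space of $L^2$ states killed by $\mathsf H$. Since $\mathsf H=\frac12(\Delta_{1,0}+\Delta_{2,0})$ commutes with $\mathrm{SU}(2)$, this group acts on $\CH_W$.

We also use $d_W\coloneqq Q_1-Q_2^*$. The definitions and Proposition~\ref{prop:algebra} give, on states,
\begin{equation}\label{eq:derham}
 d_W^2=0,\qquad \{d_W,d_W^*\}=2\mathsf H,\qquad d_W=e^{-\operatorname{Re}W}d_0\,e^{\operatorname{Re}W}.
\end{equation}

\subsection{Hodge decomposition}
Let $D$ be one of the operators $Q_{\alpha,m}$ or $d_W$. Its principal part has constant coefficients. By the usual cutoff and mollification argument, smooth compactly supported states are dense for the graph norms of $D$, of $D^*$, and of the pair $(D,D^*)$. Likewise, an $L^2$ state killed by $\{D,D^*\}$ is killed by $D$ and $D^*$. Hence
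\[
 L^2=(\ker D\cap\ker D^*)\oplus\overline{\operatorname{im}D}\oplus\overline{\operatorname{im}D^*}.
\]
If $\Pi$ is the projection to the first summand, then
\begin{equation}\label{eq:pairing}
 \langle u,u'\rangle=\langle\Pi u,u'\rangle\qquad\text{for all $L^2$ states with $Du=0$ and $D^*u'=0$.}
\end{equation}
We write $\Pi_m$ for this projection when $D=Q_{1,m}$, and call the states in its image \emph{$m$-harmonic}. The image of $\Pi_0$ is $\CH_W$.

\section{Decay in the matter directions}\label{sec:decay}

Let $q_m$ be the quadratic form of $\frac12(\Delta_{1,m}+\Delta_{2,m})=\Delta_{1,m}+8mJ$. We write $q_m\geq U$ if $q_m(u)\geq\int U|u|^2$ for all smooth compactly supported states $u$.

\begin{lemma}\label{lem:bounds}
There is a constant $C$, independent of $m$, such that $q_m\geq|dW|^2-C|\partial^2W|$ and $q_m\geq|\mu|^2-C|\phi|$.
\end{lemma}

\begin{proof}
The operator $\Delta_{\alpha,m}$ is the sum of three terms: the corresponding nonnegative operator for $W=0$, the function $|dW|^2$, and a fermion bilinear whose coefficients are second derivatives of $W$ and $\overline W$. This gives the first bound.

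For the second, $\sum_\alpha\{Q_{\alpha,m},\lambda_\alpha^{a*}\}=2\mu_a$. With $I_\alpha=\lambda_\alpha^*\cdot\mu$, it follows that $\sum_\alpha\{Q_{\alpha,m},I_\alpha\}$ is $2|\mu|^2$ plus a matrix of norm $O(|\phi|)$. As $\{I_\alpha,I_\alpha^*\}=|\mu|^2$, the Cauchy--Schwarz inequality gives
\[
 \int(2|\mu|^2-C|\phi|)|u|^2\leq2q_m(u)^{1/2}\bigl\||\mu|u\bigr\|\leq q_m(u)+\int|\mu|^2|u|^2.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:decay}
\begin{enumerate}
\item If $W$ is confining and $\Psi\in\CH_W$, then $e^{|\phi|}\Psi\in L^2$.
\item If $W$ is strongly confining, then for each $j$ there is $C_j$ such that $\|e^{|\phi|^2}u\|\leq C_j\|u\|$ for all $m\in[0,1]$ and all $m$-harmonic states $u$ of spin $j$.
\item If $W$ is strongly confining of degree $k$, there is $\varepsilon>0$ such that $e^{\varepsilon|\phi|^k}\Psi$ is square-integrable on $\{|\mu|\leq2\}$ for all $\Psi\in\CH_W$.
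\end{enumerate}
\end{proposition}

\begin{proof}
For invariant functions $\chi_1,\chi_2$ of $\phi$ with $\chi_1^2+\chi_2^2=1$, we have the localization formula
\[
 q_m(u)=\sum_i\Bigl(q_m(\chi_iu)-\bigl\||\nabla\chi_i|u\bigr\|^2\Bigr).
\]
Suppose that $W$ is confining. For large $|\phi|$, we take the $\chi_i$ to be functions of $|\mu|/|\phi|$ which change between $\frac12$ and $1$. Their gradients are bounded, so Lemma~\ref{lem:bounds} gives $q_m\geq U(\phi)$ with $U\to\infty$.

If $W$ is strongly confining, then $|dW|\geq\varepsilon|\phi|^{k-1}$ at large distance in a conical neighbourhood of $\mu^{-1}(0)$. Using functions of $|\mu|/|\phi|^2$, we obtain $U\geq\varepsilon|\phi|^4-C$ everywhere, and $U\geq\varepsilon|\phi|^{2k-2}-C$ on a smaller conical neighbourhood $\Omega$.

We now apply Agmon's method \cite{Agmon}. If $u$ is $m$-harmonic of spin $j$ and $g(\phi)$ is invariant, bounded and Lipschitz, then
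\[
 q_m(e^gu)=\bigl\||\nabla g|e^gu\bigr\|^2+8mj\|e^gu\|^2 .
\]
For $m=0$, no assumption on the spin is needed. Let $g\geq0$ satisfy $U-|\nabla g|^2\to\infty$. Applying the identity to bounded Lipschitz truncations of $g$, we obtain $\|e^gu\|\leq C_j\|u\|$. The three statements follow by taking, outside a compact set, $g=|\phi|$, $g=|\phi|^2$ and $g=\varepsilon\theta(\phi/|\phi|)|\phi|^k$. Here $\theta\geq0$ is supported in $\Omega$ and equals $1$ near $\mu^{-1}(0)$, and $\varepsilon$ is small.
\end{proof}

\section{Localization over the quotient}\label{sec:local}

Let $I_W\subset\C[Y]$ be the ideal of functions $\xi(W)$, where $\xi$ is an invariant polynomial vector field on $V$. It is the invariant part of the Jacobian ideal, so its zero set is $Y_W$. We have
\begin{equation}\label{eq:homotopy}
 \{Q_1,\iota_\xi\}=\xi(W).
\end{equation}

Let $W$ be confining. For $f\in\C[Y]$ and $\Psi\in\CH_W$, the state $f\Psi$ is closed and the state $\bar f\Psi$ is coclosed. Both are in $L^2$ by Proposition~\ref{prop:decay}. By \eqref{eq:pairing}, the formula $f\cdot\Psi=\Pi_0(f\Psi)$ makes $\CH_W$ a $\C[Y]$-module. By \eqref{eq:homotopy}, it is a module over the Artinian ring $\C[Y]/I_W$. This defines the decomposition
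\[
 \CH_W=\bigoplus_{y\in Y_W}\CH_{W,y}.
\]

\begin{proposition}[Finite determinacy]\label{prop:determinacy}
Let $W$ be confining, $y\in Y_W$, and $\fm\subset\C[Y]$ the maximal ideal of $y$. There is an integer $n$ such that the following hold for every $W'\in W+\fm^n$.
\begin{enumerate}
\item There is a neighbourhood of $y$ which meets $Y_{W+t(W'-W)}$ exactly in $y$ for all $t\in[0,1]$.
\item If $W'$ is confining, there is a spin-preserving isomorphism $\CH_{W,y}\cong\CH_{W',y}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We choose $n$ and $f\notin\fm$ with $f\fm^{n-2}\subset I_W$. Then
\[
 f\,d(W'-W)=\sum_l\xi_l(W)\,g_l\,dk_l
\]
with $g_l\in\fm$, $k_l\in\C[Y]$ and invariant vector fields $\xi_l$. We define an equivariant endomorphism of $T^*V$ over $\{f\neq0\}$ by $A(\eta)=f^{-1}\sum_l\eta(\xi_l)g_l\,dk_l$. It vanishes on $\pi^{-1}(y)$, and $d(W+t(W'-W))=(1+tA)dW$. The function $\det(1+tA)$ is invariant and equals $1$ at $y$. This proves (1).

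The image of $A$ is killed by $\iota_{\sigma\phi}$. Therefore $\Lambda(1+A)$ commutes with $\iota_{\sigma\phi}$ and intertwines $dW\wedge$ with $dW'\wedge$. We multiply $\Lambda(1+A)$ and its inverse by invariants not vanishing at $y$, so as to obtain polynomial matrices $T$ and $T'$. By \eqref{eq:dolbeault}, they intertwine the operators $Q_1$ for $W$ and $W'$. Moreover, $TT'=T'T$ is an invariant not vanishing at $y$.

Composing $T$ and $T'$ with the harmonic projections gives spin-preserving maps between $\CH_W$ and $\CH_{W'}$. By Proposition~\ref{prop:decay} and \eqref{eq:pairing}, they are $\C[Y]$-linear, and their composites are given by the action of $TT'$. This proves (2).
\end{proof}

\section{Deformation of the superpotential}\label{sec:deformation}

\begin{proposition}\label{prop:deformation}
If $W$ and $W'$ are strongly confining and have the same leading form, then $\dim\CH_W=\dim\CH_{W'}$.
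\end{proposition}

\begin{proof}
We would like to multiply ground states by $e^{\pm g}$, where $g=\operatorname{Re}(W'-W)$. We first move them into the region where they decay fast enough.

Let $\eta^a=\frac12(\lambda_1^{a*}-\lambda_2^a)$. Then $\{d_W,\eta^a\}=\partial_{x^a}+\mu_a$, so
\[
 R\coloneqq\{d_W,\mu\cdot\eta\}=|\mu|^2+\mu\cdot\partial_x+\sum_a[d_W,\mu_a]\eta^a .
\]
The last term involves only the mutually anticommuting operators $\psi_1,\psi_2^*,\eta$, so it is nilpotent. After Fourier transform in $x$, the other terms become the function $|\mu|^2+i\mu\cdot p$. Thus $R$ is invertible on $\{|\mu|\geq1\}$. Its inverse is a Fourier multiplier in $x$ whose norm is bounded by a polynomial in $|\phi|$. Since $R$ commutes with $d_W$, the operator $\kappa=(\mu\cdot\eta)R^{-1}$ satisfies $\{d_W,\kappa\}=1$ there.

Let $\chi$ be a smooth function of $|\mu|$, equal to $1$ for $|\mu|\leq1$ and to $0$ for $|\mu|\geq2$. We put
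\[
 T=1-\{d_W,(1-\chi)\kappa\}=\chi+[d_W,\chi]\kappa .
\]
For $\Psi\in\CH_W$, the states $T\Psi$ and $T^*\Psi$ are supported in $\{|\mu|\leq2\}$. As $g$ has smaller degree than $W$, Proposition~\ref{prop:decay}(3) shows that $\alpha=e^{-g}T\Psi$ and $\beta=e^gT^*\Psi$ are in $L^2$. By \eqref{eq:derham}, $d_{W'}\alpha=0$ and $d_{W'}^*\beta=0$.

The state $\Psi-T^2\Psi$ is the image under $d_W$ of an $L^2$ state. Hence $\langle\alpha,\beta\rangle=\langle T^2\Psi,\Psi\rangle=\|\Psi\|^2$. By \eqref{eq:pairing}, sending $\Psi$ to the harmonic projection of $\alpha$ is an injection $\CH_W\to\CH_{W'}$. We conclude by symmetry.
\end{proof}

\begin{lemma}\label{lem:generic}
Let $W\in\C[Y]$, $y\in Y$ with maximal ideal $\fm$, and $n\geq1$. For $k$ sufficiently large and divisible, a generic invariant form $W_0$ of degree $k$ is strongly confining. There are $W',W''\in\C[Y]$ with leading form $W_0$ such that
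\begin{enumerate}
\item $W'\in W+\fm^n$, and all points of $Y_{W'}\smallsetminus\{y\}$ are nondegenerate;
\item all points of $Y_{W''}$ are nondegenerate.
\end{enumerate}
\end{lemma}

\begin{proof}
For $k$ sufficiently divisible, the invariant forms of degree $k$ have no common zero outside the nullcone. Critical points of a form lie in its zero set, so the first assertion follows from Bertini's theorem.

For $k$ large, the invariants in $W+\fm^n$ with leading form $W_0$ form a nonempty affine space $P$. Moreover, $P\to\C[Y]/\fm_{y'}^3$ is onto for every $y'\neq y$. Indeed, the direction of $P$ contains the products of fixed generators of $\fm^n$ with all polynomials of degree at most two in fixed generators of $\C[Y]$.

Let $v$ lie in the closed orbit over $y'$, with stabilizer $L$ and slice representation $N=V/\g v$. By Luna's slice theorem \cite{Luna}, $P$ maps onto the space $(N^*)^L\oplus(S^2N^*)^L$ of linear and quadratic terms along the slice. The $L$-modules $V$, $\g$ and $\fl$ are orthogonal, and $N\oplus\g\cong V\oplus\fl$. A module is orthogonal exactly when it is self-dual and its irreducible summands of symplectic type have even multiplicities. Hence $N$ is orthogonal.

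It follows that having a degenerate critical point at $y'$ is a condition of codimension greater than $\dim N^L$ on $P$. There are finitely many Luna strata, and that of $y'$ has dimension $\dim N^L$. A generic element of $P$ therefore satisfies (1). The same argument with $\C[Y]$ in place of $\fm^n$ gives (2).
\end{proof}

\section{Vanishing theorems from the mass deformation}\label{sec:mass}

In this section and the next, $W$ is strongly confining.

\subsection{Negligible states}
We use two growth conditions on smooth states.
\begin{itemize}
\item A state is \emph{moderate} if, for some $\varepsilon>0$, each of its derivatives is $O((1+r)^Ne^{-\varepsilon|\phi|^2})$ for some $N$.
\item A state is \emph{Gaussian} if, for some $\varepsilon>0$, each of its derivatives is $O(e^{-\varepsilon(r^2+|\phi|^2)})$.
\end{itemize}
Both classes are stable under invariant differential operators with polynomial coefficients. Let $u$ be an $m$-harmonic state of given spin, with $m\leq1$. By Proposition~\ref{prop:decay}(2) and interior elliptic estimates, $u$ is moderate with $\varepsilon=\frac12$.

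\begin{definition}
A closed tempered state is \emph{negligible} if it is orthogonal to every coclosed Gaussian state.
\end{definition}

For example, $Q_1u$ is negligible for every tempered distribution state $u$. By \eqref{eq:pairing}, so is every closed $L^2$ state killed by $\Pi_0$.

\begin{lemma}\label{lem:negligible}
A closed moderate state $u$ of given spin is negligible if and only if $\Pi_m(e^{-m\rho}u)=0$ for all sufficiently small $m>0$.
\end{lemma}

\begin{proof}
Let $\beta$ be coclosed and Gaussian. For small $m>0$, the states $e^{-m\rho}u$ and $e^{m\rho}\beta$ are in $L^2$, and are killed by $Q_{1,m}$ and $Q_{1,m}^*$ respectively. So $\langle u,\beta\rangle=\langle u_m,e^{m\rho}\beta\rangle$, where $u_m=\Pi_m(e^{-m\rho}u)$. Conversely, for small $m>0$, the state $\beta=e^{-m\rho}u_m$ is coclosed and Gaussian, and $\langle u,\beta\rangle=\|u_m\|^2$.
\end{proof}

\subsection{States of nonpositive spin}

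\begin{proposition}\label{prop:injective}
\begin{enumerate}
\item Closed moderate states of negative spin are negligible.
\item Ground states have spin zero, and no nonzero ground state is negligible.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:gap}, we have $\Delta_{1,m}\geq8m$ in negative spin. So $\Pi_m$ vanishes there for $m>0$, which gives (1).

Let $\Psi\in\CH_W$ have spin $j\leq0$, and put $u=e^{-m\rho}\Psi$. Then $Q_{1,m}u=0$ and $Q_{1,m}^*u=-2m[Q_1^*,\rho]u$. Therefore
\begin{equation}\label{eq:small}
 \|Q_{1,m}^*u\|^2\leq Cm^2\int(r^2+|\phi|^2)e^{-4mr^2+2m|\phi|^2}|\Psi|^2=o(m)\qquad(m\to0).
\end{equation}
The last equality follows from dominated convergence, since $mr^2e^{-4mr^2}$ is bounded.

Because of the gap in spin $j-\frac12$, we may write $u'\coloneqq u-\Pi_mu=Q_{1,m}\eta$ with $8m\|\eta\|^2\leq\|u'\|^2$. Then $\|u'\|^2=\langle\eta,Q_{1,m}^*u\rangle$, so $8m\|u'\|^2\leq\|Q_{1,m}^*u\|^2$. By \eqref{eq:small}, we get $\|\Pi_mu\|\to\|\Psi\|$.

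If $j<0$, this forces $\Psi=0$. Positive spins are then excluded by $\mathrm{SU}(2)$-symmetry. If $j=0$, we conclude by Lemma~\ref{lem:negligible}.
\end{proof}

\subsection{Multiplication by functions of positive spin}

\begin{proposition}\label{prop:torsion}
Let $f\in\C[\g\times V]^G$ be homogeneous of degree $j>0$ in $\sigma$. Then $f\Psi$ is negligible for every $\Psi\in\CH_W$.
\end{proposition}

\begin{proof}
The state $f\Psi$ is closed and moderate, of spin $j$. For $0<m\leq\frac14$, we put $u_m=\Pi_m(e^{-m\rho}f\Psi)$ and $n(m)=\|u_m\|^2$. Dominated convergence, as in \eqref{eq:small}, gives
\begin{equation}\label{eq:upper}
 n(m)\leq\|e^{-m\rho}f\Psi\|^2=o(m^{-j}).
\end{equation}
We show that $n(m_1)>0$ implies $n(m)\geq\varepsilon m^{-j}$ for $m\leq m_1$. With \eqref{eq:upper} and Lemma~\ref{lem:negligible}, this proves the proposition.

For $t>0$, the state $e^{-t\rho}u_{m+t}$ is in $L^2$ and is killed by $Q_{1,m}^*$. By \eqref{eq:pairing},
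\[
 n(m+t)=\langle e^{-m\rho}f\Psi,e^{-t\rho}u_{m+t}\rangle=\langle u_m,e^{-t\rho}u_{m+t}\rangle,
\]
and therefore $n(m+t)\leq\|e^{-t\rho}u_m\|^2$. By Proposition~\ref{prop:decay}(2) and H\"older's inequality, the right-hand side is at most $e^{Ct}n(m)$. So $e^{-Cm}n(m)$ is nonincreasing. Wherever $n$ is differentiable, Fatou's lemma gives
\begin{equation}\label{eq:derivative}
 n'(m)\leq-2\int\rho\,|u_m|^2 .
\end{equation}
In particular, $ru_m\in L^2$ for almost all $m$.

For such an $m$, we write $Q_{\alpha,m}=Q_\alpha+mS_\alpha$. We have
\[
 \{S_\alpha,S_\alpha^*\}=|\nabla\rho|^2=8\rho+12|\phi|^2 .
\]
As $u_m$ is $m$-harmonic, $\|Q_1u_m\|^2+\|Q_1^*u_m\|^2=m^2\int|\nabla\rho|^2|u_m|^2$. Since $\Delta_{1,0}=\Delta_{2,0}$, the same holds with $Q_2$ in place of $Q_1$. Now \eqref{eq:gap} and the triangle inequality give
\[
 16mj\,n(m)=\|Q_{2,m}u_m\|^2+\|Q_{2,m}^*u_m\|^2\leq4m^2\int(8\rho+12|\phi|^2)|u_m|^2 .
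\]
Combining this with \eqref{eq:derivative} and Proposition~\ref{prop:decay}(2), we obtain
\[
 n'(m)\leq\Bigl(C-\frac jm\Bigr)n(m)\qquad\text{almost everywhere.}
\]
If $n(m_1)>0$, then $\log n(m)-Cm$ is finite and nonincreasing on $(0,m_1]$. The increment of a nonincreasing function is at most the integral of its derivative. Hence $n(m)\geq e^{-Cm_1}(m_1/m)^jn(m_1)$, as claimed.
\end{proof}

\section{Nondegenerate critical orbits}\label{sec:nondegenerate}

Let $y\in Y_W$ be nondegenerate. We choose $v\in\mu^{-1}(0)$ in the closed orbit over $y$, and put $L=G_v$ and $N=V/\g v$. We have $\det N\cong\det\fl$, so the identity component of $L$ acts trivially on $\det N$. If $L$ is finite, all of $L$ does. We let $e\in\C[Y]$ be a lift of the idempotent of $\C[Y]/I_W$ corresponding to $y$. Then
\begin{equation}\label{eq:idempotent}
 \Psi-e\Psi\ \text{ is negligible for all }\Psi\in\CH_{W,y}.
\end{equation}

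\subsection{The Koszul complex}
Near $Gv$, the critical locus of $W$ is $Gv$. Every orbit in $\pi^{-1}(y)$ has $Gv$ in its closure, so $Gv$ is the only critical orbit over $y$. Thus, in $Z\coloneqq\g\times V$, the part of $\{\sigma\phi=0,\ dW=0\}$ lying over $y$ is
\[
 Z_y=\{(\sigma,\phi)\mid\phi\in Gv,\ \sigma\phi=0\}\cong G\times^L\fl .
\]

\begin{lemma}\label{lem:koszul}
Locally along $Z_y$, the $\Z/2$-graded complex $(\mathcal O_Z\otimes\Lambda V^*,\delta)$ is isomorphic, up to parity, to the Koszul complex of functions cutting out $Z_y$ transversally. Its cohomology is an equivariant line bundle $\CL$ on $Z_y$, with fibre $\det N^*$ at $(0,v)$.
\end{lemma}

\begin{proof}
By equivariance, we may work near a point $(\sigma_0,v)$. We choose coordinates such that the first $b$ axes span $\g v$. For $i\leq b$, we put $t_i=2(\sigma\phi)^i$ and $\theta_i=\psi_2^i$. For $i>b$, we put $t_i=\partial_iW$ and $\theta_i=\psi_2^{i*}$. The functions $t_i$ vanish on $Z_y$, and by nondegeneracy their differentials are independent. Their number is the codimension of $Z_y$.

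We have $\delta=\sum_i(t_i\theta_i+t_i'\theta_i^*)$ for some functions $t_i'$, and $\delta^2=0$ says that $\sum t_it_i'=0$. As $(t_i)$ is a regular sequence, $t_i'=\sum_jB_{ij}t_j$ for a skew matrix $B$. Conjugation by the exponential of $\frac12\sum B_{ij}\theta_i^*\theta_j^*$ identifies $\delta$ with $\sum t_i\theta_i$. At $(0,v)$, the functions $t_i'$ vanish to second order, so $B$ vanishes. The fibre of the cohomology is then the top exterior power of the annihilator of $\g v$.
\end{proof}

\subsection{Orbits with infinite stabilizer}

\begin{proposition}\label{prop:unstable}
If $\dim L>0$, then $\CH_{W,y}=0$.
\end{proposition}

\begin{proof}
We construct an algebra acting on closed moderate states modulo negligible ones, and then find a relation in it.

Let $\CD=\CD(Z)\otimes\operatorname{End}(\Lambda V^*)$, where $\CD(Z)$ is the ring of algebraic differential operators on $Z$. We give $\CD$ the differential $[\delta,-]$ and let $P\in\CD$ act by $e^{-h}Pe^h$. This operator has polynomial coefficients. Since $\CD$ supercommutes with $\bar d$, formula \eqref{eq:dolbeault} shows that invariant cocycles preserve closed moderate states, and that their adjoints preserve coclosed Gaussian states. Hence $\HO(\CD)^G$ acts on
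\[
 \mathcal M=\{\text{closed moderate states}\}/\{\text{negligible ones}\}.
\]

The infinitesimal action of $e_a$ is a sum $L_a+\bar L_a$. Here $L_a\in\CD$ acts on $\sigma,\phi,\psi_2$, and $\bar L_a$ acts on the remaining variables. Cartan's formula gives $\bar L_a=\{\bar d,\bar\iota_a\}$, where $\bar\iota_a$ is contraction with a vector field in the variables $x,\bar\sigma,\bar\phi$. This contraction supercommutes with $\CD$. If $u$ is a closed state and $(P^a)$ is an equivariant family of even cocycles, invariance of $u$ gives
\[
 \sum_aP^aL_au=-Q_1\sum_aP^a\bar\iota_au .
\]
So such sums $\sum P^aL_a$ act by zero on $\mathcal M$.

The differential of $\CD$ is $\mathcal O_Z$-linear, and its cohomology is supported on $\{\sigma\phi=0,\ dW=0\}$. The class of $e$ is a central idempotent which cuts out the part supported on $Z_y$. The action on the cohomology of $\delta$ gives an isomorphism
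\[
 e\HO(\CD)\cong\CD(Z_y,\CL).
\]
Indeed, this is a local statement. By Lemma~\ref{lem:koszul} and the K\"unneth formula, it reduces to the differential $[t\theta,-]$ on $\C\langle t,\partial_t,\theta,\theta^*\rangle$, whose cohomology is $\C$.

It follows that $e\mathcal M$ is a module over the quantum Hamiltonian reduction
\[
 \mathcal A=\CD(Z_y,\CL)^G/(\CD(Z_y,\CL)\g)^G\cong\CD(\fl)^L/(\CD(\fl)\ad\fl)^L .
\]
The isomorphism is reduction in stages for $Z_y=G\times^L\fl$. There is no twist, because $\fl$ acts trivially on $\det N$. The grading by spin corresponds to the grading in which linear functions on $\fl$ have degree $1$.

Let $\ft\neq0$ be a Cartan subalgebra of $\fl$, with Weyl group $\mathcal W$. The Harish-Chandra homomorphism induces an isomorphism \cite{LS1,LS2}
\[
 \CD(\fl)^{L^\circ}/(\CD(\fl)\ad\fl)^{L^\circ}\cong\CD(\ft)^{\mathcal W}.
\]
It restricts to the Chevalley isomorphisms on invariant functions and on invariant operators with constant coefficients. Let $f_i\in\C[\fl]^L$ and $D_j\in S(\fl)^L$ be homogeneous generators of positive degree. Their images generate ideals of finite codimension in $\C[\ft]$ and $S(\ft)$. So the quotient of $\CD(\ft)$ by the left ideal that they generate is finite-dimensional. Since $\ft\neq0$, this quotient is zero. Averaging over $\mathcal W$ and then over $L/L^\circ$, we obtain a relation
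\begin{equation}\label{eq:unit}
 1=\sum_ia_if_i+\sum_jb_jD_j\qquad\text{in }\mathcal A .
\end{equation}

Now let $\Psi\in\CH_{W,y}$. Its class lies in $e\mathcal M$ by \eqref{eq:idempotent}. Each $f_i$ extends to an invariant polynomial on $Z$ which is homogeneous of positive degree in $\sigma$. So $f_i$ kills the class of $\Psi$, by Proposition~\ref{prop:torsion}. Each $D_j$ has negative spin, so it kills this class by Proposition~\ref{prop:injective}. By \eqref{eq:unit}, $\Psi$ is negligible. Hence $\Psi=0$ by Proposition~\ref{prop:injective}(2).
\end{proof}

\subsection{Orbits with finite stabilizer}

\begin{proposition}\label{prop:stable}
If $L$ is finite, then $\dim\CH_{W,y}=1$.
\end{proposition}

\begin{proof}
We take the Fourier transform in $x$, with dual variable $p$, and put $w=\mu+\nu+ip\in\g$. The configuration space becomes the real quadric
\[
 M=\{(\sigma,\phi,w)\in Z\times\g\mid\operatorname{Re}w=\mu+\nu\}.
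\]
Formula \eqref{eq:dolbeault} becomes $Q_1=\bar\partial_b+\delta'$, where $\delta'=\lambda_1\cdot w+\delta$ and $\bar\partial_b$ is the tangential Cauchy--Riemann operator of $M$. Indeed, for a coordinate $z$ on $Z$, the operator $\partial_{\bar z}+\partial_{\bar z}h$ becomes the vector field $\partial_{\bar z}+i\,\partial_{\bar z}(\mu+\nu)\cdot\partial_p$, which kills $\sigma$, $\phi$ and $w$.

We have $\{\delta',\delta'^*\}=F\coloneqq|w|^2+4|\sigma\phi|^2+|dW|^2$, and $\{\bar\partial_b,\delta'^*\}$ is a nilpotent polynomial matrix. So $\kappa=\delta'^*\{Q_1,\delta'^*\}^{-1}$ satisfies $\{Q_1,\kappa\}=1$ on $\{F\neq0\}$. By the \L ojasiewicz inequality, $\kappa$ and its derivatives grow polynomially on closed semialgebraic subsets of $\{F\neq0\}$. The zero set of $F$ lies over $Y_W$. Its part over $y$ is the compact orbit $Kz_0$, where $z_0=(0,v,0)$.

We compute the cohomology near $Kz_0$. If $\xi\in\g$ and $\xi z_0$ is tangent to $M$, then $d\mu(\xi v)=0$. This forces $\xi\in\kk$. By counting dimensions, $M$ meets $Gz_0$ transversally along $Kz_0$. Let $S\subset Z\times\g$ be a small $L$-stable complex ball transverse to $Gz_0$ at $z_0$. Projection along $G$-orbits then identifies $U/K$ with $S/L$, for a $K$-stable neighbourhood $U\subset M$ of $Kz_0$.

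The orbit $Kz_0$ is totally real, and $\dim S=\dim Z$. So the projection maps $T^{0,1}M$ isomorphically to $T^{0,1}S$. The complex of states on $U$ is therefore the $L$-invariant Dolbeault complex on $S$ with values in the holomorphic complex defined by $\delta'$. By Lemma~\ref{lem:koszul}, the latter resolves a one-dimensional skyscraper sheaf at $z_0$. Its fibre is $\det\g^*\otimes\det N^*$, on which $L$ acts trivially.

By the Dolbeault lemma, the cohomology of states on $U$ is one-dimensional. This holds for smooth states and for distributions, with or without compact support. By Serre duality, there are smooth compactly supported states $\alpha$ and $\beta$ on $U$, respectively closed and coclosed, with $\langle\alpha,\beta\rangle=1$. By \eqref{eq:pairing}, $\Pi_0\alpha\neq0$. Since $(1-e)\alpha$ has a smooth compactly supported primitive, $\Pi_0\alpha$ lies in $\CH_{W,y}$.

For the upper bound, let $\chi\in C_c^\infty(U)$ be invariant and equal to $1$ near $Kz_0$. The operator $T=\chi+[Q_1,\chi]\kappa$ commutes with $Q_1$. For $\Psi\in\CH_{W,y}$, the state $T\Psi$ has a class in the compactly supported cohomology of $U$. It suffices to show that $\Psi=0$ if this class vanishes. We say that a state is exact if it has a tempered primitive.

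The closed state $u=\Psi-T\Psi$ vanishes near $Kz_0$. Let $\chi'$ be a smooth function of $|e|$, equal to $0$ for $|e|\leq\frac13$ and to $1$ for $|e|\geq\frac23$. The only zeros of $F$ in its support are the points of $Kz_0$, so $\chi'\kappa u$ is tempered. The closed state $u'=u-Q_1(\chi'\kappa u)$ is supported in $\{|e|\leq\frac23\}$. We write $e(1-e)=\xi(W)$. Then \eqref{eq:homotopy} gives
\[
 eu'=Q_1\bigl((1-e)^{-1}\iota_\xi u'\bigr).
\]
So $eu$ is exact. If the class of $T\Psi$ vanishes, it follows that $e\Psi$ is exact. Then $\Psi$ is negligible by \eqref{eq:idempotent}, and $\Psi=0$ by Proposition~\ref{prop:injective}(2).
\end{proof}

\section{Comparison with BPS cohomology}\label{sec:bps}

\subsection{Stalks of the BPS sheaf}
Let $\varpi\colon V/G\to Y$ be the map from the quotient stack. We use the following result.

\begin{theorem}[{\cite[Theorem~1.1 and Lemma~9.1]{Hennecart}, \cite{Kinjo}}]\label{thm:decomposition}
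The complex $\varpi_*\Q_{V/G}$ is a direct sum of shifted simple perverse sheaves. The functor $\varpi_*$ commutes with the vanishing cycle functor of any function on $Y$.
\end{theorem}

If $V$ has stable points, $\varpi_*\Q_{V/G}$ is the constant sheaf over their image. Then $\IC(Y)$ is a direct summand of $\varpi_*\Q_{V/G}[\dim V-\dim G]$. So in all cases
\begin{equation}\label{eq:summand}
 \BPS_W\ \text{ is a direct summand of }\ \bigoplus_{a\in\C}\varpi_*\varphi^p_{W-a}\Q_{V/G}[\dim V-\dim G].
\end{equation}
In particular, $\BPS_W$ is supported on $Y_W$. At an isolated point $y$ of $Y_W$, its stalk lies in degree zero by perversity. We denote the dimension of this stalk by $b_y(W)$.

\begin{lemma}\label{lem:bpsmorse}
Let $y\in Y_W$ be nondegenerate. Then $b_y(W)=1$ if the closed orbit over $y$ has finite stabilizer, and $b_y(W)=0$ otherwise.
\end{lemma}

\begin{proof}
With the notation of \S\ref{sec:nondegenerate}, the vanishing cycle sheaf over $y$ is the rank one local system on $\mathrm BL$ given by $\det N$, placed in degree $\dim L$. If $\dim L>0$, its cohomology vanishes in degree zero, and $b_y(W)=0$ by \eqref{eq:summand}. If $L$ is finite, the local system is trivial, and the two complexes in \eqref{eq:summand} agree near $y$.
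\end{proof}

\begin{lemma}\label{lem:conservation}
Let $(W_t)_{t\in[0,1]}$ be a continuous family of invariants of bounded degree, and $O\subset Y$ an open subset in the classical topology. If all the sets $Y_{W_t}\cap O$ lie in one compact subset of $O$, then $\sum_{y\in O}b_y(W_t)$ is independent of $t$.
\end{lemma}

\begin{proof}
We may assume that $V$ has stable points. We embed $Y$ in an affine space $\mathbf A$ and extend the $W_t$ to polynomials on $\mathbf A$. Let $\Lambda\subset T^*\mathbf A$ be the set of pairs $(y,\eta)$ such that $\pi^*\eta$ vanishes at some point of $\pi^{-1}(y)$. It is the image of a closed invariant set under a quotient map, so it is closed.

A generic point of the singular support of $\IC(Y)$ is detected by the vanishing cycles of a polynomial. So \eqref{eq:summand}, applied to all polynomials, shows that $\Lambda$ contains this singular support. The graph of $dW_t$ meets $\Lambda$ only over $Y_{W_t}$. By the microlocal index formula \cite{Ginsburg}, $b_y(W_t)$ is the local intersection number of this graph with the characteristic cycle of $\IC(Y)$. The lemma follows from conservation of intersection numbers.
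\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $W$ be confining and $y\in Y_W$. Then $\CH_{W,y}$ has spin zero and dimension $b_y(W)$.
\end{theorem}

\begin{proof}
We choose $n$ as in Proposition~\ref{prop:determinacy}, and $W',W''$ as in Lemma~\ref{lem:generic}. For a strongly confining potential, the theorem holds at every nondegenerate point, by Propositions~\ref{prop:unstable} and \ref{prop:stable} and Lemma~\ref{lem:bpsmorse}. In particular, it holds for $W''$.

Along the segment joining $W'$ and $W''$, the leading form is fixed, so the critical points in $\mu^{-1}(0)$ remain bounded. Proposition~\ref{prop:deformation} and Lemma~\ref{lem:conservation} give
\[
 \sum_{z\in Y_{W'}}\dim\CH_{W',z}=\dim\CH_{W''}=\sum_{z\in Y_{W''}}b_z(W'')=\sum_{z\in Y_{W'}}b_z(W').
\]
All points $z\neq y$ of $Y_{W'}$ are nondegenerate, so their terms cancel. Hence $\dim\CH_{W',y}=b_y(W')$. This space has spin zero by Proposition~\ref{prop:injective}.

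Finally, Proposition~\ref{prop:determinacy}(2) gives a spin-preserving isomorphism $\CH_{W,y}\cong\CH_{W',y}$. Proposition~\ref{prop:determinacy}(1) and Lemma~\ref{lem:conservation} give $b_y(W)=b_y(W')$.
\end{proof}

Theorem~\ref{thm:intro} follows by summing over $y$. Corollary~\ref{cor:morse} then follows from Lemma~\ref{lem:bpsmorse}.

\appendix

\section{The supersymmetry algebra}\label{app:algebra}

\begin{proof}[Proof of Proposition~\ref{prop:algebra}]
The functions $c$ and $\rho$ are $\mathrm{SU}(2)$-invariant, so the $Q_{\alpha,m}$ form a doublet. Applying $\ad E^*$ to $Q_{1,m}^2=0$ gives $\{Q_{\alpha,m},Q_{\beta,m}\}=0$.

Let $f=c+m\rho$. Then $f_x=\nu+4mx$, $f_{\bar\sigma}=[x,\sigma]+2m\sigma$, and
\begin{align*}
 Q_{1,m}={}&\lambda_1\cdot(\partial_x+f_x+\mu)+2\lambda_2\cdot(\partial_{\bar\sigma}+f_{\bar\sigma})\\
 &+2\psi_1\cdot(\partial_{\bar\phi}-m\phi+x\phi)+2\psi_2\cdot\sigma\phi+\psi_2^*\cdot\partial W,\\
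 Q_{2,m}^*={}&2\lambda_1^*\cdot(-\partial_{\bar\sigma}+f_{\bar\sigma})+\lambda_2^*\cdot(\partial_x-f_x+\mu)\\
 &+2\psi_1^*\cdot\phi^*\sigma-2\psi_2^*\cdot(\partial_\phi+m\bar\phi+\phi^*x)-\psi_1\cdot\overline{\partial W}.
\end{align*}
We expand the anticommutator using $\{\theta A,\theta'A'\}=\frac12\{\theta,\theta'\}\{A,A'\}+\frac12[\theta,\theta'][A,A']$, for fermions $\theta,\theta'$ and scalar operators $A,A'$.

The terms without fermions are
\[
 4(f_{\bar\sigma}\cdot\partial_x-f_x\cdot\partial_{\bar\sigma}+\mu\cdot f_{\bar\sigma})
 +4(\phi^*\sigma\cdot\partial_{\bar\phi}-\sigma\phi\cdot\partial_\phi+\phi^*[\sigma,x]\phi-2m\,\phi^*\sigma\phi).
\]
The terms of order zero cancel, leaving
\[
 -4\bigl([\sigma,x]\cdot\partial_x+[\sigma,\sigma^*]\cdot\partial_{\bar\sigma}+\sigma\phi\cdot\partial_\phi-\phi^*\sigma\cdot\partial_{\bar\phi}\bigr)+8m(\sigma\cdot\partial_x-2x\cdot\partial_{\bar\sigma}).
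\]

We turn to the bilinear terms. In the coefficients of $\lambda_1\psi_2^*$ and $\psi_1\lambda_2^*$, the derivatives of $\mu$ cancel the $x$-derivatives of $\phi^*x$ and $x\phi$. The terms involving $W$ vanish by symmetry of the Hessian. The remaining terms are
\[
 4\sum_\alpha\Bigl(\sum_{a,b}[e_a,\sigma]^b\lambda_\alpha^a\lambda_\alpha^{b*}+\sum_{i,j}\sigma_{ij}\psi_\alpha^i\psi_\alpha^{j*}\Bigr)-8m(\lambda_1\cdot\lambda_2^*+\psi_1\cdot\psi_2^*).
\]
There is no ordering constant, since $\sigma$ has trace zero on $\g$ and on $V$.

Altogether, $\{Q_{1,m},Q_{2,m}^*\}=8mE-4\sum_a\sigma^a\mathsf G_a$, where $\mathsf G_a$ is the infinitesimal gauge transformation attached to $e_a$. The operators $\mathsf G_a$ kill states. Finally, we apply $\ad E^*$. Since $[E^*,Q_{1,m}]=-Q_{2,m}$ and $[E^*,Q_{2,m}^*]=Q_{1,m}^*$, this gives \eqref{eq:gap}.
\end{proof}

\section{Examples}\label{app:examples}

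We prove Corollary~\ref{cor:examples}. For a quiver with potential, critical points are modules over the Jacobi algebra. Closed orbits correspond to semisimple modules, and stable orbits to simple ones. A closed orbit is nondegenerate if the module has no self-extensions.

\subsection{Laufer's curve}
Let $W=\tr(A^2B-B^4/4)$ on pairs of $n\times n$ matrices. This potential describes $n$ branes on Laufer's flopping curve \cite{AK}. Its gradient is $(AB+BA,\,A^2-B^3)$.

We claim that $|dW|/|\phi|\to\infty$ on $\{|\mu|\leq|\phi|\}$. Otherwise there is a sequence in this set with $R=|\phi|\to\infty$, $|dW|=O(R)$ and $\phi/R\to(A_0,B_0)\neq0$. The limit lies in $\mu^{-1}(0)$, so it is semisimple. It satisfies $A_0B_0=-B_0A_0$ and $B_0^3=0$. In each simple summand, $\ker B_0$ is a nonzero submodule. Hence $B_0=0$, and $A_0$ is normal. On the other hand,
\[
 2A^3=\{A,B\}B^2-B\{A,B\}B+B^2\{A,B\}+O(R^2)=o(R^3).
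\]
So $A_0^3=0$, a contradiction. Since $|\partial^2W|=O(|\phi|^2)$, the potentials $W_t=W+t\tr(B^2/2-B)$ are confining. Their critical points in $\mu^{-1}(0)$ are uniformly bounded for $t\in[0,1]$.

The Jacobi algebra of $W_1$ has relations $AB=-BA$ and $A^2=B^3-B+1$. They imply $A^3=A$, so the algebra is spanned by the nine elements $A^iB^j$ with $0\leq i,j\leq2$. It has five one-dimensional modules: two with $B=0$ and three with $A=0$. It also has a two-dimensional simple module, with $A^2=B^2=1$. It is therefore $\C^5\times\mathrm{Mat}_2(\C)$. Theorem~\ref{thm:main} and Lemmas~\ref{lem:bpsmorse} and \ref{lem:conservation} give Corollary~\ref{cor:examples}(1).

\subsection{Tripled ADE quivers}
We take the double of an ADE quiver, with arrows $a,a^\vee$, and add a loop $\omega_i$ at each vertex. Following \cite{CKV}, we consider
\[
 W_s=\tr\Bigl(\omega\sum_a[a,a^\vee]\Bigr)-\sum_i\tr\Bigl(\frac{t_i}3\omega_i^3+s_i\omega_i\Bigr),\qquad\omega=\sum_i\omega_i,
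\]
where $t\cdot\alpha\neq0$ for all roots $\alpha$. The element $\omega$ is central in the Jacobi algebra. A simple module on which $\omega=z$ is a simple module over the deformed preprojective algebra $\Pi^{z^2t+s}$.

We use three facts about Dynkin quivers \cite{CBH}.
\begin{itemize}
\item The simple $\Pi^0$-modules are the vertex modules.
\item If $\lambda$ is orthogonal to no root, $\Pi^\lambda$ has no nonzero finite-dimensional module.
\item If $\lambda$ is orthogonal to exactly one positive root $\alpha$, there is a unique simple module. It has dimension vector $\alpha$ and no self-extensions.
\end{itemize}
For $s=0$, the first two facts show that the only closed critical orbit is the origin. Hence every $W_s$ is strongly confining.

For generic $s$, each positive root $\alpha$ gives two simple modules, one for each solution of $(z^2t+s)\cdot\alpha=0$. All these values of $z$ are nonzero and distinct, so different simple modules have no extensions. On a self-extension, $\omega=z+\gamma\epsilon$, where $\epsilon$ is the canonical square-zero endomorphism and $\gamma\in\C$. Taking the trace of the relations over $\C[\epsilon]$ gives $2z\gamma\,t\cdot\alpha=0$. So $\gamma=0$ and the extension splits. Corollary~\ref{cor:morse} and Proposition~\ref{prop:deformation} give Corollary~\ref{cor:examples}(2), for all $s$.

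\begin{thebibliography}{BDIKP25}

\bibitem[ADD17]{ADD} C.~Asplund, F.~Denef, E.~Dzienkowski, \emph{Massive quiver matrix models for massive charged particles in AdS}, arXiv:1510.04398.

\bibitem[Agm82]{Agmon} S.~Agmon, \emph{Lectures on exponential decay of solutions of second-order elliptic equations}, Princeton University Press, 1982.

\bibitem[AK06]{AK} P.~Aspinwall, S.~Katz, \emph{Computation of superpotentials for D-branes}, Comm. Math. Phys. 264 (2006).

\bibitem[BDIKP25]{BDIKP} C.~Bu, B.~Davison, A.~Ib\'a\~nez N\'u\~nez, T.~Kinjo, T.~P\u adurariu, \emph{Cohomology of symmetric stacks}, arXiv:2502.04253.

\bibitem[BMN02]{BMN} D.~Berenstein, J.~Maldacena, H.~Nastase, \emph{Strings in flat space and pp waves from $\mathcal N=4$ super Yang Mills}, JHEP 04 (2002) 013.

\bibitem[CBH98]{CBH} W.~Crawley-Boevey, M.~Holland, \emph{Noncommutative deformations of Kleinian singularities}, Duke Math. J. 92 (1998).

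\bibitem[CKV01]{CKV} F.~Cachazo, S.~Katz, C.~Vafa, \emph{Geometric transitions and $\mathcal N=1$ quiver theories}, arXiv:hep-th/0108120.

\bibitem[Dav26]{Davison} B.~Davison, \emph{BPS cohomology in geometry and representation theory}, arXiv:2601.08004.

\bibitem[DaM20]{DM} B.~Davison, S.~Meinhardt, \emph{Cohomological Donaldson--Thomas theory of a quiver with potential, and quantum enveloping algebras}, Invent. Math. 221 (2020).

\bibitem[Den02]{Denef} F.~Denef, \emph{Quantum quivers and Hall/hole halos}, JHEP 10 (2002) 023.

\bibitem[DeM11]{DenefMoore} F.~Denef, G.~Moore, \emph{Split states, entropy enigmas, holes and halos}, JHEP 11 (2011) 129.

\bibitem[Gin86]{Ginsburg} V.~Ginsburg, \emph{Characteristic varieties and vanishing cycles}, Invent. Math. 84 (1986).

\bibitem[Hen24]{Hennecart} L.~Hennecart, \emph{Cohomological integrality for symmetric quotient stacks}, arXiv preprint, 2024.

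\bibitem[HH02]{HH} D.~Hasler, J.~Hoppe, \emph{Zero energy states in supersymmetric matrix models}, arXiv:hep-th/0211226.

\bibitem[Hit00]{Hitchin} N.~Hitchin, \emph{$L^2$-cohomology of hyperk\"ahler quotients}, Comm. Math. Phys. 211 (2000).

\bibitem[HKY15]{HKY} K.~Hori, H.~Kim, P.~Yi, \emph{Witten index and wall crossing}, JHEP 01 (2015) 124.

\bibitem[KaS00]{KacSmilga} V.~Kac, A.~Smilga, \emph{Normalized vacuum states in $\mathcal N=4$ supersymmetric Yang--Mills quantum mechanics with any gauge group}, Nuclear Phys. B 571 (2000).

\bibitem[Kin24]{Kinjo} T.~Kinjo, \emph{Decomposition theorem for good moduli morphisms}, arXiv:2407.06160.

\bibitem[KL91]{KL} S.~Klimek, A.~Lesniewski, \emph{Local rings of singularities and $N=2$ supersymmetric quantum mechanics}, Comm. Math. Phys. 136 (1991).

\bibitem[KoS11]{KS} M.~Kontsevich, Y.~Soibelman, \emph{Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson--Thomas invariants}, Commun. Number Theory Phys. 5 (2011).

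\bibitem[LS95]{LS1} T.~Levasseur, J.~T.~Stafford, \emph{Invariant differential operators and an homomorphism of Harish-Chandra}, J. Amer. Math. Soc. 8 (1995).

\bibitem[LS96]{LS2} T.~Levasseur, J.~T.~Stafford, \emph{The kernel of an homomorphism of Harish-Chandra}, Ann. Sci. \'Ecole Norm. Sup. 29 (1996).

\bibitem[Lun73]{Luna} D.~Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France 33 (1973).

\bibitem[LY16]{LeeYi} S.-J.~Lee, P.~Yi, \emph{Witten index and noncompact dynamics}, JHEP 06 (2016) 089.

\bibitem[MR19]{MR} S.~Meinhardt, M.~Reineke, \emph{Donaldson--Thomas invariants versus intersection cohomology of quiver moduli}, J. Reine Angew. Math. 754 (2019).

\bibitem[PR98]{PR} M.~Porrati, A.~Rozenberg, \emph{Bound states at threshold in supersymmetric quantum mechanics}, Nuclear Phys. B 515 (1998).

\bibitem[SeS96]{SegalSelby} G.~Segal, A.~Selby, \emph{The cohomology of the space of magnetic monopoles}, Comm. Math. Phys. 177 (1996).

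\bibitem[Smi04]{Smilga} A.~Smilga, \emph{Weak supersymmetry}, Phys. Lett. B 585 (2004).

\bibitem[SS98]{SS} S.~Sethi, M.~Stern, \emph{D-brane bound states redux}, Comm. Math. Phys. 194 (1998).

\bibitem[SS00]{SSinv} S.~Sethi, M.~Stern, \emph{Invariance theorems for supersymmetric Yang--Mills theories}, Adv. Theor. Math. Phys. 4 (2000).

\bibitem[Wit82]{Witten} E.~Witten, \emph{Constraints on supersymmetry breaking}, Nuclear Phys. B 202 (1982).

\bibitem[Yi97]{Yi} P.~Yi, \emph{Witten index and threshold bound states of D-branes}, Nuclear Phys. B 505 (1997).

\end{thebibliography}

\end{document}
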